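\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,enumitem,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HP}{\mathbb{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ha}{\mathcal{H}^1}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Co}{\operatorname{Co}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The cracktip and the hinge:\\ planar Griffith minimizers without connectedness}
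\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the planar Griffith energy from below by an average of one-dimensional energies, one for each projection of the crack. The bound shows that the opening cracktip is a global minimizer. It also produces a global minimizer with a disconnected crack, the \emph{hinge}, so that the classification of Labourie, Lemenant and Nahon is false without connectedness. We extend their classification to cracks with one unbounded component and a bounded family of other components, and we characterize the cracktip and the hinge by a single blow-down. Finally, with no topological assumption, we prove that a crack having one cracktip blow-up at a point is a $C^{1,\alpha}$ arc up to that point.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix $\lambda,\mu$ with $\mu>0$ and $\lambda+\mu>0$, and let $\A M=\lambda\operatorname{tr}(M)I_2+2\mu M$. For $\Om\subset\R^2$ open, $K\subset\Om$ relatively closed and $u\in H^1_\loc(\Om\setminus K,\R^2)$, the Griffith energy is
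$$\G(u,K|\Om)=\int_{\Om\setminus K}\A e(u):e(u)+\Ha(K\cap\Om),$$
where $e(u)$ is the symmetric gradient. We write $\sigma=\A e(u)$ for the stress and $W=\sigma:e(u)$.

The scalar model for this problem is the Mumford--Shah functional. There, Bonnet \cite{Bo} classified the connected global minimizers, Bonnet and David \cite{BD} proved that the cracktip is one of them, and regularity up to the tip is due to \cite{AM,DFG}. Recent preprints \cite{De,OA} prove the Mumford--Shah conjecture. In particular, by \cite{De}, the scalar classification needs no connectedness assumption; see also \cite{DDF}.

For the Griffith energy, partial regularity was obtained in \cite{BIL} for connected cracks, and by Friedrich, Labourie and Stinson \cite{FLS1,FLS2} in general. Labourie, Lemenant and Nahon \cite{LLN} then proved that a global minimizer with connected crack is a line, a triple junction or an opening cracktip, and they described connected cracks locally. Their work leaves open whether the cracktip is actually a minimizer, whether connectedness is needed, and whether a crack can spiral at its tip. We answer these three questions.

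\begin{definition}
A pair $(u,K)$ is \emph{admissible} if it has locally finite energy and every ball centered on $K$ meets $K$ in positive length. A \emph{competitor} in a ball $B\Subset\Om$ is an admissible pair $(v,L)$ equal to $(u,K)$ outside $B$. It is \emph{topological} if any two points outside $B\cup K$ that lie in different components of $\Om\setminus K$ also lie in different components of $\Om\setminus L$.

The pair is a \emph{minimizer} if $\G(u,K|B)\le\G(v,L|B)$ for all balls and all competitors, and a \emph{topological minimizer} if this holds for topological competitors. A \emph{global minimizer} is a topological minimizer in $\R^2$.
\end{definition}

Four pairs will play a role. We identify $(x,y)\in\R^2$ with $z=x+iy$.
\begin{itemize}
\item[i)] (Line) $K$ is a line and $e(u)=0$.
\item[ii)] (Triple junction) $K$ consists of three half-lines meeting at $120^\circ$, and $e(u)=0$.
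\item[iii)] (Cracktip) $K_*=(-\infty,0]$, $f(z)=\sqrt z$ and $\Lambda=\pi/4$.
\item[iv)] (Hinge) $K_*=(-\infty,-1]\cup[1,+\infty)$, $f(z)=\sqrt{1-z^2}$ and $\Lambda=\pi/2$.
\end{itemize}
In the last two cases the square root is the principal one, and the displacement is
\begin{equation}\label{eq_model}
u_*=c\begin{pmatrix}\frac{1}{2(\lambda+\mu)}\re f-\frac{y}{2\mu}\im f'\\[4pt] \frac2E\im f-\frac y{2\mu}\re f'\end{pmatrix},\qquad E=\frac{4\mu(\lambda+\mu)}{\lambda+2\mu},\qquad c=\sqrt{\frac{E}{4\Lambda}}.
\end{equation}
We keep these names after an isometry, a rescaling $u\mapsto r^{-1/2}u(r\cdot)$, a change of sign, or the addition of a rigid motion. Example iii) is the cracktip of \cite{LLN}. Both fields \eqref{eq_model} are classical solutions of Westergaard type \cite{We}. In the hinge, the half-planes $\{\pm y>0\}$ rotate in opposite directions about the ligament $(-1,1)$:
\begin{equation}\label{eq_hinge_infinity}
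u_*=\pm\frac{2c}E\,(y,-x)+O(|z|^{-1})\quad\text{as }|z|\to\infty.
\end{equation}
The crack lips interpenetrate on one side, which the energy $\G$ allows.

\subsection{Main results}

\begin{theorem}\label{main1}
The cracktip and the hinge are minimizers in $\R^2$. In particular, they are global minimizers.
\end{theorem}

So the cracktip does occur in the list of \cite{LLN}, and that list is incomplete for disconnected cracks. The hinge has no scalar counterpart, because it relies on a rigid motion that vanishes at exactly one point. At large scales it is arbitrarily flat and has arbitrarily small normalized elastic energy. Hence these two conditions do not imply regularity for Griffith minimizers, and the jump condition of \cite{FLS1} cannot be replaced by smallness of the energy (compare \cite[Remark 2.5(iv)]{FLS1}).

The proof rests on the following observation. When all cracks lie on one line and open normally, the stress is a superposition of uniaxial stresses carried by straight lines that avoid the crack. We therefore slice an arbitrary competitor along all such lines. The Fourier slice theorem controls its elastic energy and a weighted Crofton formula controls its length, and the same weight on directions is sharp for both. The equality case gives the next two theorems.

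\begin{theorem}\label{main2}
Let $(u,K)$ be a global minimizer.
\begin{enumerate}[label=(\alph*)]
\item If one of its blow-downs is a cracktip, then $(u,K)$ is a cracktip.
\item If one of its blow-downs is a line and $\R^2\setminus K$ is connected, then $(u,K)$ is a hinge.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main3}
Let $(u,K)$ be a global minimizer with $K\ne\emptyset$. Assume that the union of the bounded components of $K$ is bounded, as is the case when $K$ has finitely many components. Then $K$ has one, two or three unbounded components.
\begin{enumerate}[label=(\alph*)]
\item If it has one, then $(u,K)$ is a line, a triple junction or a cracktip.
\item If it has two or three, then either $(u,K)$ is a hinge, or all its blow-downs are triple junctions.
\end{enumerate}
\end{theorem}

Our local result makes no assumption on the components of $K$.

\begin{theorem}\label{main4}
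Let $(u,K)$ be a topological minimizer in $\Om$ and let $z\in K$.
\begin{enumerate}[label=(\alph*)]
\item If one blow-up at $z$ is a cracktip, then near $z$ the set $K$ is a single arc ending at $z$. This arc is $C^{1,\alpha}$ up to $z$ for every $\alpha<1$, and the blow-up at $z$ is unique up to adding a rigid motion.
\item If $(u,K)$ is a minimizer and one blow-up at $z$ is a line, then near $z$ the set $K$ is a smooth curve through $z$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor_connected}
If $(u,K)$ is a topological minimizer and $K$ is connected, then $K$ is a locally finite union of arcs that are $C^{1,\alpha}$ up to their endpoints, for some $\alpha>0$. They meet only in threes, at $120^\circ$.
\end{corollary}

We do not prove the full analogue of the Mumford--Shah conjecture: components of $K$ might still accumulate at a point where no blow-up is a line or a cracktip. We also do not decide whether the last alternative of Theorem \ref{main3}(b) occurs.

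\subsection{Organization of the paper}
Section \ref{sec_prelim} collects known results and a lemma on smooth convergence. Section \ref{sec_tomo} contains the slicing inequality and the proof of Theorem \ref{main1}, and does not use Section \ref{sec_prelim}. In Section \ref{sec_cone} we study minimizers that are close to a half-line or a line on a long range of scales. Section \ref{sec_eps} deduces two $\eps$-regularity statements, and Section \ref{sec_proofs} proves the remaining results.

\section{Preliminaries}\label{sec_prelim}

\subsection{Known results}

We write $B_{z,r}$ for open balls and $B_r=B_{0,r}$. Sequences of pairs are defined on open sets that exhaust $\R^2$. We say that $(u_n,K_n)$ \emph{converges} to $(u,K)$ if $K_n\to K$ locally in Hausdorff distance and if, on each component of $\R^2\setminus K$, $u_n-a_n\to u$ in $L^2_\loc$ for suitable rigid motions $a_n$. Limits of $\big(r^{-1/2}u(z+r\cdot),(K-z)/r\big)$ along $r_n\to0$ and $r_n\to\infty$ are called \emph{blow-ups} and \emph{blow-downs}. A point of $K$ is \emph{regular} if $K$ is a $C^{1,\alpha}$ curve through it in some neighborhood, for some $\alpha>0$. Otherwise it is \emph{singular}.

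\begin{enumerate}[label=(P\arabic*),wide]
\item\label{P1} \emph{Compactness} (\cite{LL}, see also \cite[Section 2.1]{LLN}). A topological minimizer satisfies $\G(u,K|B_{z,r})\le Cr$. Every sequence of topological minimizers has a subsequence converging to a global minimizer, and for bounded open sets $\omega$,
$$\Ha(K\cap\omega)\le\liminf\Ha(K_n\cap\omega)\le\limsup\Ha(K_n\cap\omega)\le\Ha(K\cap\overline\omega).$$

\item\label{P2} \emph{Escape paths} (\cite[Proposition 1.1 and Theorem 1.3]{LLL}). Let $(u,K)$ be a topological minimizer, $z\notin K$ and $B_{z,\ell}\subset\Om$. Then $z$ is joined in $\Om\setminus K$, by a path of length at most $\ell$, to a point at distance at least $\alpha_J\ell$ from $K$, where $\alpha_J=\alpha_J(\A)>0$. Moreover $u$ is locally bounded in $\Om$.

\item\label{P3} \emph{Flatness and a large jump} (\cite[Theorem 2.4]{FLS1}). Let $(u,K)$ be a minimizer, $z\in K$ and $B_{z,r}\subset\Om$. Let $\beta r$ be the half-width of a thinnest strip centered at $z$ that contains $K\cap B_{z,r}$. Let $a^\pm$ be the mean rigid motions of $u$ on the two parts of the ball outside the strip, and put $J=r^{-1/2}\inf_{K\cap B_{z,r}}|a^+-a^-|$. There are $\eps_0,c_0>0$ depending only on $\A$ such that, if $\beta+J^{-1}\le\eps_0$, then $K\cap B_{z,c_0r}$ is a $C^{1,1/4}$ graph.

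\item\label{P4} \emph{Connected cracks} (\cite[Theorems 5 and 6, Sections 5 and 6]{LLN}). A global minimizer with nonempty crack is a line or a triple junction if $e(u)=0$. It is a line, a triple junction or a cracktip if $K$ is connected. In any global minimizer, a simple arc of $K$ with endpoints $z,z'$ has length at most $C|z-z'|$.

For a topological minimizer with $K$ connected, the singular points are locally finite. At each of them, either all blow-ups are cracktips and small circles meet $K$ once, or all blow-ups are centered triple junctions and small circles meet $K$ three times. If a connected crack is flat enough in a ball and separates it, then it is a $C^{1,\alpha}$ graph in a smaller ball. The bound on the rescaled graph depends only on $\A$; this is the decay of flatness obtained in \cite[Section 5.3]{LLN}.

\item\label{P5} \emph{Clamped plates} (\cite[Section 3]{LLN}). Let $H^2_{0,\Gamma}$ denote the functions that are locally $H^2$-limits of smooth functions vanishing near $\Gamma$. Suppose that $\phi\in H^2_{0,\Gamma}$ and that $\Gamma$ meets every circle $\partial B_r$, $r<1$. Then $\|\phi\|_{H^2(B_1)}\le C\|\nabla^2\phi\|_{L^2(B_1)}$. If moreover $\Delta^2\phi=0$ off $\Gamma$ and no arc of $\partial B_r\setminus\Gamma$ has angle larger than $3\pi/2$, then for a universal $p>0$,
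$$\int_{B_r}|\nabla^2\phi|^2\le Cr^{1+p}\int_{B_1}|\nabla^2\phi|^2\qquad(0<r<1).$$
\end{enumerate}

We also use the Euler--Lagrange equations. Off $K$, the displacement solves the Lam\'e system. At regular points $\sigma\nu=0$ on both sides, and the curvature $\kappa$ of $K$ satisfies
\begin{equation}\label{eq_curvature}
|\kappa|=|W^+-W^-|.
\end{equation}
Alternating \eqref{eq_curvature} with Korn's inequality and the Schauder estimates for the traction problem, a $C^{1,\alpha}$ bound on $K$ gives bounds on all derivatives of $K$ and $\sigma$, up to each side.

Next, suppose that $\overline{B_r}\subset\Om$ and that $K$ crosses $\partial B_r$ transversally at regular points, with outward unit tangents $T_j$. Inner variations that translate $B_r$ give the balance of the $J$-integral,
\begin{equation}\label{eq_J}
\mathbf J+\sum_jT_j=0,\qquad \mathbf J=\int_{\partial B_r\setminus K}\big(W\nu-2(\nabla u)^T\sigma\nu\big).
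\end{equation}
No regularity is needed inside $B_r$. Let $\sigma_{op}$ be the stress of the cracktip, and $\sigma_{sl}$ that of the sliding mode with the same normalization. For $\sigma=k_1\sigma_{op}+k_2\sigma_{sl}$ one has the classical formula \cite{HB}
\begin{equation}\label{eq_Jk}
\mathbf J=(k_1^2+k_2^2,\,-2k_1k_2).
\end{equation}

\subsection{Smooth convergence}

We say that convergence is \emph{smooth} near a point of $K$ if, in a fixed neighborhood, the $K_n$ are graphs converging in every $C^k$, and the stresses converge in every $C^k$ up to each side.

\begin{lemma}\label{lem_smooth}
Let $(u_n,K_n)$ be topological minimizers converging to $(u,K)$.
\begin{enumerate}[label=(\alph*)]
\item If the limit is a cracktip or a hinge, the convergence is smooth away from the tips.
\item Suppose that the $(u_n,K_n)$ are minimizers and that the limit is a line. Let $a_n^\pm$ be rigid motions such that $u_n-a_n^\pm\to0$ locally in the two half-planes, and let $d_n=a_n^+-a_n^-$. Then $\liminf\|d_n\|>0$. Along a subsequence, the convergence is smooth away from at most one point.
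\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $R>0$. By \ref{P2}, every point of $\overline{B_R}\setminus K_n$ is joined off $K_n$ to a fixed compact subset of $\R^2\setminus K$. As $\R^2\setminus K$ is connected, this compact set may be taken connected. So for large $n$ only one component of the complement of $K_n$ meets $\overline{B_R}$. All competitors in $B_R$ are then topological, and $(u_n,K_n)$ is a minimizer there.

Let $z\in K$ not be a tip, so that the jump $[u](z)$ is nonzero. Take $z_n\in K_n$ tending to $z$ and a small $r>0$. In $B_{z_n,r}$ we have $\beta\to0$. The same rigid motion is subtracted from $u_n$ on both sides of $K$, so Korn's inequality and \ref{P1} give $\liminf J\ge r^{-1/2}|[u](z)|-C$. Thus \ref{P3} applies if $r$ is small. The resulting graphs are connected and separating, so they satisfy a uniform $C^{1,\alpha}$ bound by \ref{P4}. Hence all derivatives are uniformly bounded, and the convergence is smooth.

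(b) Take $K=\R$. Suppose that $d_n\to0$ along a subsequence. After subtracting $a_n^+$, we have $u_n\to0$ in $C^1_\loc(\R^2\setminus\R)$. In $Q=(-1,1)\times(-\frac18,\frac18)$, remove the crack, add the two vertical sides of $Q$, and multiply $u_n$ by a function of $y$ equal to $0$ near $0$ and to $1$ near $\pm\frac18$. This competitor costs $\frac12+o(1)$, whereas $\Ha(K_n\cap Q)\ge2-o(1)$. This is a contradiction.

Along a subsequence, $d_n/\|d_n\|$ converges to a nonzero rigid motion, which vanishes at one point at most. At any other $z\in K$ we get $\liminf J\ge c(z)r^{-1/2}-C$ for small $r$, with $c(z)>0$. We conclude as in (a).
\end{proof}

\section{A slicing inequality for the Griffith energy}\label{sec_tomo}

In this section $(u_*,K_*,f,\Lambda)$ is either the cracktip or the hinge, normalized as in \eqref{eq_model}. On $\HP=\{y>0\}$ we put $U=\im f$, and on $\R$ we put $g=\partial_yU=\re f'$. The trace of $U$ is nonzero exactly in the interior of $K_*$. The function $g$ vanishes there, and $|g(s)|\le\sum_j|s-s_j|^{-1/2}$, where the $s_j$ are the tips. From \eqref{eq_model}, the jump of $u_*$ across $\R$ and its stress are
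\begin{equation}\label{eq_stress}
[u_*]=\frac{4c}E\,U e_2,\qquad \sigma_*=c\begin{pmatrix}\re f'-y\im f''&-y\re f''\\-y\re f''&\re f'+y\im f''\end{pmatrix}.
\end{equation}

\subsection{The one-dimensional problem}

Let $S\subset\R$ be measurable, with $S\triangle K_*$ bounded. We say that $Z\in H^1_\loc(\overline\HP)$ is \emph{adapted} to $S$ if $\nabla Z\in L^2(\HP)$ and $U+Z=0$ a.e.\ on $\R\setminus S$. We then set
$$\X(S,Z)=\frac1\Lambda\left(\int_\HP|\nabla Z|^2-2\int_\R gZ\right)+\int_\R(\chi_S-\chi_{K_*}).$$
The function $gZ$ vanishes outside the bounded set $S\setminus K_*$. It is integrable, since $g\in L^{3/2}_\loc$ and the trace of $Z$ is in $L^3_\loc$.

This is a renormalized form of the thin one-phase energy of \cite{CRS}, without sign constraint. For the half-line, the minimality of $U$ is known in that theory. We treat both cases by the Weierstrass method of extremal fields (see \cite{CEF} for nonlocal versions), using the horizontal translates of $U$.

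\begin{lemma}\label{lem_1d}
We have $\X(S,Z)\ge0$. If $\inf_Z\X(S,Z)=0$, then $S$ is a translate of $K_*$ up to a null set.
\end{lemma}

\begin{proof}
For $v\in\R$ and $y>0$, let $q=v^2+y^2$ and define
\begin{align*}
\Theta(v,y)&=\frac{(-2v^3,\ vy)}{4v^4+y^2},&\Phi(v,y)&=\frac12\arctan\frac{2v^2}y&&\text{(cracktip)},\\
\Theta(v,y)&=\frac{(-q^{3/2}\sqrt{1+q},\ vy)}{q^2+y^2},&\Phi(v,y)&=\arctan\frac qy-y&&\text{(hinge)}.
\end{align*}
Direct differentiation gives $\partial_v\Phi=2\Theta_2$ and $\partial_y\Phi=-|\Theta|^2$. The function $U$ satisfies
$$x=\frac{y^2}{4U^2}-U^2\quad\text{(cracktip)},\qquad x=-U\sqrt{1+\frac1{U^2+y^2}}\quad\text{(hinge)},$$
and differentiating these relations gives $\nabla U=\Theta(U,y)$. Let $\Phi_1$ be a primitive of $2\Theta_1$ in $v$. For $V=U+Z$ we obtain
\begin{equation}\label{eq_null}
|\nabla V|^2=|\nabla V-\Theta(V,y)|^2+\partial_x\big[\Phi_1(V,y)\big]+\partial_y\big[\Phi(V,y)\big].
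\end{equation}

Suppose first that $Z$ has compact support. Subtract the same identity for $U$, and integrate over $\{y>h\}$:
$$\int_{y>h}\big(|\nabla V|^2-|\nabla U|^2\big)+\int_\R\big(\Phi(V(x,h),h)-\Phi(U(x,h),h)\big)dx=\int_{y>h}|\nabla V-\Theta(V,y)|^2.$$
For a.e.\ $x$ we have $V(x,\cdot)\in H^1(0,1)$, hence $V(x,h)=V(x,0)+o(\sqrt h)$. So $\Phi(V(x,h),h)$ tends to $\Lambda$ if $V(x,0)\neq0$, and to $0$ otherwise. Also $\Phi$ is bounded for $y\le1$, and $\int_\HP\nabla U\cdot\nabla Z=-\int_\R gZ$. Letting $h\to0$ we get
\begin{equation}\label{eq_1d}
\X(S,Z)\ge\frac1\Lambda\int_\HP|\nabla V-\Theta(V,y)|^2+\big|S\cap\{V(\cdot,0)=0\}\big|,
\end{equation}
in fact with equality.

For general $Z$, Hardy's inequality with logarithmic weight provides compactly supported cut-offs $\eta_n$, equal to $1$ on $B_n$, such that $\nabla(\eta_nZ)\to\nabla Z$ in $L^2$. For large $n$ the function $\eta_nZ$ is adapted to $S$, and $\X(S,\eta_nZ)\to\X(S,Z)$. Thus \eqref{eq_1d} holds for $Z$.

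For fixed $S$, the infimum in $Z$ is attained by the direct method. Indeed, if $\R\setminus S$ has positive measure, Poincar\'e's inequality gives coercivity. Otherwise we are in the case of the hinge, where $\int g=0$, and we may normalize a local mean of $Z$.

If the infimum is zero, then $\nabla V=\Theta(V,y)$ for a minimizing $Z$. As $\Theta$ is smooth, a solution of this equation is determined by its value at one point. So $V$ is a horizontal translate of $U$ or, for the cracktip, of $-U$ or $0$. The last two are excluded because $\nabla Z\in L^2$. Finally, \eqref{eq_1d} gives $S=\{V(\cdot,0)\ne0\}$ up to a null set.
\end{proof}

\subsection{Slicing the energy}

For $\tau\in\R$, let
$$P_\tau(x,y)=x+\tau y,\qquad\xi_\tau=(-\tau,1),\qquad\rho(\tau)=\frac{2}{\pi(1+\tau^2)^2}.$$
The fibers of $P_\tau$ have direction $\xi_\tau$. We have $\int\rho=\int\tau^2\rho=1$ and $\int\tau\rho=0$. By the Cauchy--Schwarz inequality, every unit vector $T$ satisfies
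\begin{equation}\label{eq_CS}
\psi(T):=\int_\R|T_1+\tau T_2|\,\rho(\tau)\,d\tau\le1,\quad\text{with equality only if }T_2=0.
\end{equation}
Let $L$ be a set of locally finite length. Write $L^r$ and $L^u$ for its rectifiable and purely unrectifiable parts, $T$ for the tangent to $L^r$, and $N_\tau(s)=\#\big(L\cap P_\tau^{-1}(s)\big)$. The \emph{defect}
$$\D(L)=\Ha(L^u)+\int_{L^r}\big(1-\psi(T)\big)d\Ha+\iint\big(N_\tau(s)-1\big)_+\,ds\,\rho(\tau)\,d\tau$$
is nonnegative and nondecreasing under inclusion.

\begin{proposition}\label{prop_slicing}
Let $(v,L)$ be any competitor of $(u_*,K_*)$ in a ball $B$. For a.e.\ $\tau$ there is $Z_\tau$ adapted to $P_\tau L$ such that
\begin{equation}\label{eq_slicing}
\G(v,L|B)-\G(u_*,K_*|B)\ge\int_\R\X(P_\tau L,Z_\tau)\,\rho(\tau)\,d\tau+\D(L).
\end{equation}
\end{proposition}

\begin{proof}
The field $M=e(v)-e(u_*)$ is in $L^2(\R^2)$ and has compact support. The difference of the elastic energies is $\int\A M:M+2\int\sigma_*:M$. Consider the longitudinal ray transform of $M$ (see \cite{Sh}),
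$$h_\tau(s)=\int_\R M(s-\tau y,y)\,\xi_\tau\cdot\xi_\tau\,dy,$$
and let $Z_\tau$ be the harmonic extension of $-\frac E{4c}h_\tau$ to $\HP$.

\medskip\noindent\textbf{Lines that avoid the crack.} For a.e.\ $s\notin P_\tau L$, the line $P_\tau^{-1}(s)$ lies in the open set $\R^2\setminus L$, and $v$ is locally absolutely continuous on it. Along this line, $(v-u_*)\cdot\xi_\tau$ has compact support and derivative $M\xi_\tau\cdot\xi_\tau$, except for a jump $-[u_*](s)\cdot\xi_\tau$ at $y=0$. By \eqref{eq_stress}, $h_\tau(s)=\frac{4c}EU(s,0)$. Thus $U+Z_\tau=0$ a.e.\ on $\R\setminus P_\tau L$.

\medskip\noindent\textbf{The quadratic term.} For a complex symmetric matrix $N$ and a real unit vector $\xi$, minimizing over the other entries of $N$ gives $\A N:\overline N\ge E|N\xi\cdot\xi|^2$. Moreover $\widehat{h_\tau}(k)=\widehat M(k,k\tau)\xi_\tau\cdot\xi_\tau$, and the harmonic extension of a function $h$ has Dirichlet energy $\frac1{2\pi}\int|k||\widehat h|^2$. Plancherel's theorem in the variables $(k,k\tau)$ yields
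\begin{equation}\label{eq_quadratic}
\int\A M:M\ge\frac E{4\pi^2}\iint\frac{|k|\,|\widehat{h_\tau}(k)|^2}{(1+\tau^2)^2}\,dk\,d\tau=\frac{4c^2}E\int_\R\left(\int_\HP|\nabla Z_\tau|^2\right)\rho(\tau)\,d\tau.
\end{equation}
In particular $Z_\tau$ is adapted to $P_\tau L$ for a.e.\ $\tau$.

\medskip\noindent\textbf{The linear term.} We claim that
\begin{equation}\label{eq_flamant}
\sigma_*(x,y)=c\int_\R g(x+\tau y)\,\xi_\tau\otimes\xi_\tau\,\rho(\tau)\,d\tau.
\end{equation}
This is a superposition of Flamant's point-load solutions. To check it, let $y>0$. The function $\tau\mapsto f'(x+\tau y)$ is holomorphic in $\HP$, bounded at infinity, and has integrable singularities on $\R$. The residue at $\tau=i$ gives
$$\int_\R f'(x+\tau y)\,\tau^j\rho(\tau)\,d\tau=\begin{cases}f'(z)-iyf''(z),&j=0,\\ yf''(z),&j=1,\\ f'(z)+iyf''(z),&j=2.\end{cases}$$
Taking real parts and comparing with \eqref{eq_stress} proves \eqref{eq_flamant}. The case $y<0$ follows by symmetry.

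The integral $\int|g(x+\tau y)||\xi_\tau|^2\rho\,d\tau$ is twice the Poisson integral of $|g|$. It is at most $C\sum_j|z-s_j|^{-1/2}$, which is in $L^2_\loc$. So Fubini's theorem applies, and
\begin{equation}\label{eq_linear}
2\int\sigma_*:M=2c\iint g\,h_\tau\,ds\,\rho\,d\tau=\frac{4c^2}E\int_\R\left(-2\int_\R gZ_\tau\right)\rho(\tau)\,d\tau.
\end{equation}

\medskip\noindent\textbf{The length.} By Besicovitch's projection theorem \cite[Theorem 18.1]{Ma}, $P_\tau L^u$ is null for a.e.\ $\tau$. The sets $L$ and $K_*$ coincide outside $B$, so the area formula gives
$$\iint(N_\tau-\chi_{K_*})\,ds\,\rho\,d\tau=\int_{L^r\cap B}\psi(T)\,d\Ha-\Ha(K_*\cap B).$$
Since $N_\tau=\chi_{P_\tau L}+(N_\tau-1)_+$, this reads
\begin{equation}\label{eq_length}
\Ha(L\cap B)-\Ha(K_*\cap B)=\iint(\chi_{P_\tau L}-\chi_{K_*})\,ds\,\rho\,d\tau+\D(L).
\end{equation}
It remains to add \eqref{eq_quadratic}, \eqref{eq_linear} and \eqref{eq_length}, and to recall that $4c^2/E=1/\Lambda$.
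\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The right-hand side of \eqref{eq_slicing} is nonnegative by Lemma \ref{lem_1d} and \eqref{eq_CS}.
\end{proof}

\section{Study of almost conical minimizers}\label{sec_cone}

\subsection{Decay towards the cone}

Let $m\in\{1,2\}$. For $m=1$, let $(u_0,K_0)$ be the cracktip, with either sign. For $m=2$, let $(u_0,K_0)=(0,\R)$. Denote the stress of $u_0$ by $\sigma_0$, and put $\Sigma_0(\theta)=\sigma_0(e^{i\theta})$. In both cases $\Sigma_0$ vanishes on the crack lips.

Let $I$ be an open interval. Suppose that, in the annulus $\{\log|z|\in I\}$, the set $K$ consists of $m$ smooth arms $\{e^{t+i\alpha_j(t)}\}$. Write
$$\alpha_1=\pi+\vartheta+\varsigma,\qquad\alpha_2=\vartheta-\varsigma,$$
with $\varsigma=0$ if $m=1$. The map $\Psi(e^{t+i\theta})=e^{t+i(\theta+\vartheta(t)-\varsigma(t)\cos\theta)}$ sends $K_0$ to $K$. With $\mathcal R_\vartheta$ the rotation of angle $\vartheta$, we define
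$$\Sigma(t,\theta)=e^{t/2}\,\mathcal R_{\vartheta(t)}^T\,\sigma\big(\Psi(e^{t+i\theta})\big)\,\mathcal R_{\vartheta(t)},\qquad\delta(t)=|\vartheta'|+|\varsigma|+|\varsigma'|+\sup_\theta|\Sigma(t,\theta)-\Sigma_0(\theta)|.$$

\begin{definition}
The pair $(u,K)$ is \emph{$\eps$-conical on $I$ with $m$ arms} if it has this form and $\delta\le\eps$ on $I$. It is \emph{unloaded} if $\int\sigma\nu=0$ on each arc of $\partial B_r\setminus K$, for $\log r\in I$.
\end{definition}

Below, $(u,K)$ is a topological minimizer in a ball containing the annulus, and $\eps$ is small. If $m=1$, it is unloaded by the equilibrium of $B_r$.

The curvature of an arm is $e^{-t}(\alpha_j''+\alpha_j'+\alpha_j'^3)(1+\alpha_j'^2)^{-3/2}$. As $\Sigma_0$ vanishes on the lips, \eqref{eq_curvature} gives
\begin{equation}\label{eq_ode}
e^t|\kappa|+|\alpha_j''+\alpha_j'|\le C\delta^2.
\end{equation}
In particular the rescaled arms are bounded in $C^2$, hence in every $C^k$. Now rescale to $t=0$ and rotate so that $\vartheta(0)=0$. On each sector, subtract a suitable rigid motion from $u$. Then $u\circ\Psi-u_0$ solves a traction problem for a small perturbation of the Lam\'e system, with data controlled by $\Psi-\mathrm{id}$. Its $H^1$ norm is at most $C\sup\delta$ by Korn's inequality. Alternating Schauder estimates with \eqref{eq_curvature}, we get, whenever $[t-2,t+2]\subset I$,
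\begin{equation}\label{eq_elliptic}
\|(\vartheta',\varsigma,\Sigma-\Sigma_0)\|_{C^k([t-1,t+1])}\le C_k\sup_{[t-2,t+2]}\delta.
\end{equation}

\begin{lemma}\label{lem_liouville}
Let $0<b<\frac12$. Let $\sigma$ be the stress of a solution of the Lam\'e system in $\R^2\setminus K_0$, smooth up to each side of $K_0\setminus\{0\}$, traction-free and unloaded. Assume that
$$r^k|\nabla^k\sigma|\le C_k\,r^{-1/2}(r^{-3/4}+r^b)\qquad\text{for all }r=|z|>0\text{ and }k\ge0.$$
Then $\sigma=0$ if $m=2$, and $\sigma\in\operatorname{Span}(\sigma_{op},\sigma_{sl})$ if $m=1$.
\end{lemma}

\begin{proof}
We work in one sector and write $\sigma=\Co\nabla^2\phi$, where $\Co$ is the cofactor matrix and $\phi$ is a biharmonic Airy function. The moment of $\sigma\nu$ on an arc is independent of $r$ and is $O(r^{3/4})$ as $r\to0$. So it vanishes, as does the resultant force. Hence $\phi$ can be normalized so that $\phi=|\nabla\phi|=0$ on both bounding rays.

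Write $\phi=\re F+y\im G$ with $F,G$ holomorphic. On the rays, $F$ is imaginary and $D=G-F'$ is real. By reflection, $F$ and $D$ are Laurent series in $z^{m/2}$. Since $\Delta\phi=2\re G'$, the growth assumption gives $|F'''|+|D''|\le C(r^{-9/4}+r^{-3/2+b})$. Only the powers $z^{-2}$ and $z^{-3/2}$ are compatible with this bound, and $z^{-2}$ cannot occur because $F$ and $D$ contain no logarithm.

Thus, up to a polynomial of degree two in $\phi$, we have $F=az^{3/2}$ and $D=ia'z^{1/2}$ with $a,a'\in\R$, and $a=a'=0$ if $m=2$. These two solutions span the opening and sliding modes. The polynomial has zero Hessian because $\sigma\to0$ at infinity.
\end{proof}

The next statement is a three-annulus estimate in the spirit of Simon \cite{Si}.

\begin{proposition}\label{prop_decay}
For $0<b<\frac12$ there are $\eps_b,C_b>0$ with the following property. If $(u,K)$ is unloaded and $\eps$-conical on $(t_0,t_1)$ with $\eps\le\eps_b$, then
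$$\delta(t)\le C_b\,\eps\,\big(e^{-\frac34(t-t_0)}+e^{-b(t_1-t)}\big).$$
The values $t_0=-\infty$ and $t_1=+\infty$ are allowed.
\end{proposition}

\begin{proof}
It suffices to treat bounded intervals. Let $\omega(t)$ be the sum of the two exponentials. If the statement fails, there is a sequence with $\eps_n\to0$ and $\sup\delta_n/(\eps_n\omega_n)\to\infty$. Rescale so that this ratio is at least half its supremum at $t=0$. Since $\delta_n\le\eps_n$, we have $\omega_n(0)\to0$. So the intervals exhaust $\R$, and
$$\delta_n(t)\le2\delta_n(0)\,(e^{-3t/4}+e^{bt}).$$
By \eqref{eq_elliptic}, a subsequence of $(\vartheta_n',\varsigma_n,\Sigma_n-\Sigma_0)/\delta_n(0)$ converges smoothly to a limit $(\dot\vartheta',\dot\varsigma,\dot\Sigma)$. This limit has the same growth and is nonzero at $t=0$.

By \eqref{eq_ode}, the limits $\dot\alpha_j'$ solve $\dot\alpha_j''+\dot\alpha_j'=0$. They are multiples of $e^{-t}$, which grows too fast as $t\to-\infty$. Hence $\dot\vartheta'=\dot\varsigma'=0$. For $m=1$, the equations satisfied by $\Sigma$ depend on the arm only through $\vartheta'$ and its derivatives. For $m=2$, we have $\Sigma_0=0$. In both cases the geometry contributes nothing to the linearized equations, so $\dot\sigma(e^{t+i\theta})=e^{-t/2}\dot\Sigma(t,\theta)$ satisfies the assumptions of Lemma \ref{lem_liouville}.

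We finish with \eqref{eq_J}. Since the pair is unloaded, $\mathbf J$ does not change when a rigid motion is subtracted in a sector. The remaining rotation along an arc is obtained by integrating derivatives of $\sigma$, so $\mathbf J$ is a quadratic expression in $\sigma$ and $\nabla\sigma$.

If $m=2$, then $\dot\sigma=0$. Also $|T_1+T_2|=O(\delta_n(0)^2)$ at $t=0$, which gives $\dot\varsigma=0$. If $m=1$, then $\dot\sigma=k_1\sigma_{op}+k_2\sigma_{sl}$. In the frame rotated by $\vartheta_n(0)$ we have $T_1=-e_1+o(\delta_n(0))$, so linearizing \eqref{eq_J} and \eqref{eq_Jk} gives $k_1=k_2=0$. In both cases the limit vanishes, a contradiction.
\end{proof}

From now on we fix $\eps=\eps_{1/4}$ and say \emph{conical} for $\eps$-conical.

\subsection{Rigidity}

\begin{proposition}\label{prop_rigidity}
Let $(u,K)$ be a global minimizer that is conical on $(0,\infty)$ with $m$ arms. If $m=1$, it is a cracktip. If $m=2$, it is a line or a hinge.
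\end{proposition}

\begin{proof}
\textbf{Step 1: the pair is unloaded.} Let $\mathbf F$ be the resultant of $\sigma\nu$ on an arc of $\partial B_r\setminus K$; it does not depend on $r>1$. Let $R>2$ and $\mathbf v\in\R^2$. Add $\partial B_2$ to the crack, and add $\mathbf v\log(R/|z|)/\log(R/2)$ to $u$ in the corresponding sector of $B_R\setminus B_2$. This is a topological competitor, so
$$0\le4\pi-2\,\mathbf F\cdot\mathbf v+\frac{C|\mathbf v|^2}{\log(R/2)}.$$
Letting $R\to\infty$, and then taking $\mathbf v$ to be a large multiple of $\mathbf F$, we get $\mathbf F=0$.

\medskip\noindent\textbf{Step 2: asymptotics.} Proposition \ref{prop_decay} gives $\delta(t)\le Ce^{-3t/4}$, and \eqref{eq_elliptic} gives the same decay for derivatives. After a rotation, $\vartheta\to0$ at infinity. Writing $\Psi=\mathrm{id}+X$, for large $r=|z|$ we have
\begin{equation}\label{eq_X}
|X|+r|\nabla X|+r^2|\nabla^2X|\le Cr^{1/4}.
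\end{equation}
Recall that the second derivatives of a vector field are linear combinations of the first derivatives of its symmetric gradient. Thus $\nabla^2u=O(r^{-3/2})$, and in each sector there is a rigid motion $a$ such that $\nabla(u-a)=O(r^{-1/2})$. For $w=(u-a)\circ\Psi-u_0$ we then have $\nabla e(w)=O(r^{-9/4})$, so $\nabla^2w=O(r^{-9/4})$. Integrating twice from infinity and adjusting the constant in $a$, we get
\begin{equation}\label{eq_w}
|w|+r|\nabla w|\le Cr^{-1/4}.
\end{equation}
If $m=2$, we denote the two rigid motions by $a^\pm$.

\medskip\noindent\textbf{Step 3: the separated case.} Suppose that $m=2$ and that the two sectors lie in different components of $\R^2\setminus K$. Replace $K\cap B_R$ by the chord joining the two points of $K\cap\partial B_R$. Replace $u$ by $a^\pm$ on the two sides of the chord, and interpolate between $a^\pm$ and $u$ in $B_{2R}\setminus B_R$. By \eqref{eq_w}, this topological competitor has elastic energy $O(R^{-1/2})$ in $B_{2R}$. By separation, every line perpendicular to the chord meets $K\cap B_R$, so $\Ha(K\cap B_R)$ is at least the length of the chord. Hence $\int_{B_R}W=O(R^{-1/2})$ and $e(u)=0$. By \ref{P4}, the pair is a line.

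\medskip\noindent\textbf{Step 4: choice of a model.} In the remaining cases every competitor in a large ball is topological, so $(u,K)$ is a minimizer. If $m=1$, we take $(u_*,K_*)=(u_0,K_0)$ and subtract $a$ from $u$.

If $m=2$, we apply Lemma \ref{lem_smooth}(b) to a blow-down sequence, for which $d_n=R_n^{-1/2}(a^+-a^-)(R_n\cdot)$. It shows that $a^+-a^-$ is not constant, so this rigid motion is a rotation about some point. By \eqref{eq_hinge_infinity}, there is a horizontal hinge $(u_*,K_*)$ centered at that point with $u_*-a^\pm=O(1/r)$. We compose $\Psi$ with the corresponding translation, which preserves \eqref{eq_X}.

In both cases, after a translation, a rescaling, a change of sign and the subtraction of a rigid motion, $(u_*,K_*)$ is given by \eqref{eq_model}. Near infinity,
$$K=\Psi(K_*),\qquad(u-a)\circ\Psi=\tilde u_*+w,\qquad\tilde u_*:=u_*-a,\qquad|\nabla\tilde u_*|\le Cr^{-1/2}.$$
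Here $a$ is rigid in each sector, and \eqref{eq_X} and \eqref{eq_w} hold.

\medskip\noindent\textbf{Step 5: exchanging the two ends.} Let $A_R=B_{2R}\setminus B_R$. For a function $\eta:A_R\to[0,1]$ with $|\nabla\eta|\le C/R$, put
$$\Psi_\eta=\mathrm{id}+\eta X,\qquad K_\eta=\Psi_\eta(K_*\cap A_R),\qquad u_\eta=a+(\tilde u_*+\eta w)\circ\Psi_\eta^{-1}.$$
Let $\G_\eta$ be the energy of this pair in $\Psi_\eta(A_R)$. We change variables and expand in $\nabla(\eta X)=O(R^{-3/4})$ and $\nabla(\eta w)=O(R^{-5/4})$. This gives $\G_\eta=\G_0+\ell_R(\eta)+O(R^{-1/2})$, where $\ell_R$ is linear. Consequently
\begin{equation}\label{eq_exchange}
\G_\eta+\G_{1-\eta}=\G_0+\G_1+O(R^{-1/2}).
\end{equation}
Choose $\eta=1$ near $\partial B_R$ and $\eta=0$ near $\partial B_{2R}$. Let $(v_R,L_R)$ be the pair equal to $(u,K)$ inside $\Psi_\eta(A_R)$, to $(u_\eta,K_\eta)$ on it, and to $(u_*,K_*)$ outside. Let $(v_R',L_R')$ be built in the opposite order, using $1-\eta$. The second pair is a competitor of $(u,K)$ in $B_{3R}$, so its energy is at least that of $(u,K)$. By \eqref{eq_exchange},
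\begin{equation}\label{eq_almost}
\G(v_R,L_R|B_{3R})-\G(u_*,K_*|B_{3R})\le CR^{-1/2}.
\end{equation}

\medskip\noindent\textbf{Step 6: the equality case.} We apply Proposition \ref{prop_slicing} to $(v_R,L_R)$. By \eqref{eq_almost}, both terms on the right of \eqref{eq_slicing} tend to $0$.

First, $\D(K\cap B_s)\le\D(L_R)\to0$ for every $s$. So $K$ is rectifiable with horizontal tangents, and almost every line meets $K$ at most once. In particular each arm is a horizontal half-line. Let $\Gamma$ be one of them, and suppose that $K$ is not contained in the line through $\Gamma$. Then $K$ has a compact subset $K'$ of positive length lying strictly on one side of that line. For an interval of values of $\tau$ we have $P_\tau K'\subset P_\tau\Gamma$, and $P_\tau K'$ has positive measure by the area formula. This gives a set of positive measure of lines meeting $K$ twice, which is impossible. Thus $K$ lies in a horizontal line.

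Second, outside a fixed ball, both $K$ and $L_R$ consist of $m$ arms of slope less than $\frac12$, with the same starting points. So $P_\tau L_R=P_\tau K$ for $|\tau|\le1$ and large $R$. It follows that $\inf_Z\X(P_\tau K,Z)=0$ for a.e.\ $|\tau|\le1$. By Lemma \ref{lem_1d}, $K$ is a translate of $K_*$ up to a null set, hence exactly, by admissibility.

Let $u_*'$ be the corresponding translate of $u_*$. By Step 4, $\nabla(u-u_*')=O(r^{-5/4})$, so $u-u_*'$ is bounded. It solves the traction-free Lam\'e system in $\R^2\setminus K$. Testing this system with $\zeta_n(u-u_*')$, where $\zeta_n\to1$ are cut-offs with $\|\nabla\zeta_n\|_{L^2}\to0$, gives $e(u-u_*')=0$.
\end{proof}

\section{Epsilon-regularity}\label{sec_eps}

We pass from rigidity to regularity by stopping at the first scale where a minimizer is no longer conical. This is the usual scheme in the scalar theory \cite{Da}.

\begin{proposition}\label{prop_tip}
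Let $(u_n,K_n)$ be topological minimizers converging to a cracktip with tip at $0$. Along a subsequence, there are singular points $z_n\to0$ of $K_n$ such that $(u_n,K_n)$, recentered at $z_n$, is conical on $(-\infty,0)$ with one arm.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_smooth}(a), for large $n$ the set $K_n$ crosses $\partial B_1$ exactly once, transversally. A compact one-dimensional manifold cannot have exactly one boundary point, so $K_n\cap B_1$ contains a singular point $z_n$. By the same lemma, $z_n\to0$. We recenter at $z_n$ and let
$$t_n=\inf\{t<0:\ (u_n,K_n)\text{ is conical on }(t,0)\}.$$
Smooth convergence gives $t_n\to-\infty$.

Suppose that $t_n$ is finite for all large $n$, and rescale by $e^{t_n}$. By \ref{P1} and \eqref{eq_elliptic}, a subsequence converges to a global minimizer that is conical on $(0,\infty)$. It is a cracktip by Proposition \ref{prop_rigidity}. The origin is singular along the sequence, so by Lemma \ref{lem_smooth}(a) it is the tip of the limit. The convergence is then smooth on $\{e^{-1}\le|z|\le e\}$, where the limit has $\delta=0$. Hence $(u_n,K_n)$ is conical on $(t_n-1,0)$ for large $n$, contrary to the definition of $t_n$.
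\end{proof}

\begin{proposition}\label{prop_flat}
Let $(u_n,K_n)$ be minimizers converging to a line, and suppose that $0$ is a singular point of every $K_n$. Along a subsequence, there are real numbers $t_n\to-\infty$ such that $(u_n,K_n)$ is conical on $(t_n,0)$ with two arms, and the pairs rescaled by $e^{t_n}$ converge to a hinge having a tip at $0$.
\end{proposition}

\begin{proof}
The exceptional point in Lemma \ref{lem_smooth}(b) must be $0$. We define $t_n$ as above, with two arms, and again $t_n\to-\infty$. If $t_n=-\infty$, then $K_n\cap B_1$ is connected and meets every small centered circle twice. By \ref{P4} the origin would be regular. So $t_n$ is finite.

By Proposition \ref{prop_rigidity}, a subsequence of the rescaled pairs converges to a line or a hinge, whose crack contains $0$. If the limit is a line, the exceptional point is again $0$, and we contradict the definition of $t_n$ as before. So the limit is a hinge, and $0$ is one of its tips by Lemma \ref{lem_smooth}(a).
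\end{proof}

\section{Proof of the main results}\label{sec_proofs}

We will use that the blow-up of a hinge at either tip is a cracktip, which is clear from \eqref{eq_model}.

\begin{proof}[Proof of Theorem \ref{main4}]
(a) Apply Proposition \ref{prop_tip} to the blow-up sequence, with radii $r_n$. For large $n$, the set $K$ has exactly one singular point in $B_{z,r_n/2}$. These balls shrink to $z$, so this point is $z$. Hence the pair, centered at $z$, is conical on some interval $(-\infty,t_1)$.

By Proposition \ref{prop_decay}, $\delta(t)\to0$ as $t\to-\infty$. We may therefore apply that proposition with any $b<\frac12$, and get $\delta(t)\le Ce^{bt}$. By \eqref{eq_ode}, the curvature at distance $r$ from $z$ is $O(r^{2b-1})$, so the arc is $C^{1,2b}$ up to $z$. Finally $\vartheta$ converges and $\Sigma\to\Sigma_0$, so the blow-up is unique.

(b) Suppose that $z$ is singular. By Proposition \ref{prop_flat}, some blow-up at $z$ is a hinge with a tip at the origin. By a diagonal argument, another blow-up at $z$ is a cracktip. By (a), no blow-up at $z$ can then be a line. So $z$ is regular, and $K$ is smooth near $z$.
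\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_connected}]
By \ref{P4} and Theorem \ref{main4}(a), it remains to consider a triple junction point, say $0$. Apply \ref{P5} at a small scale to the Airy function of $u$, which belongs to $H^2_{0,K}$ by \cite[Section 2.2]{LLN}. This gives $\int_{B_r}|\sigma|^2\le Cr^{1+p}$. By \ref{P4}, the three arms satisfy uniform $C^{1,\alpha}$ bounds in each rescaled dyadic annulus. So $|\sigma|^2\le C|z|^{p-1}$ by the Schauder estimates. By \eqref{eq_curvature}, the tangent of each arm is H\"older continuous up to $0$. The angles are those of the blow-up.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $R_n\to\infty$ be the radii of the given blow-down.

(a) By Proposition \ref{prop_tip}, $K$ has exactly one singular point, and the pair centered there is conical on $(-\infty,\log R_n)$ for infinitely many $n$. Proposition \ref{prop_decay} gives $\delta\equiv0$, so $(u,K)$ is a cracktip.

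(b) As $\R^2\setminus K$ is connected, $(u,K)$ is a minimizer. The set $K$ has a singular point, since otherwise it would contain a closed curve or a properly embedded line, and would separate the plane. We center at such a point and apply Proposition \ref{prop_flat} to the blow-down sequence. Let $s_n=e^{t_n}R_n$.

If $s_n\to\infty$, then a hinge with a tip at $0$ is a blow-down of $(u,K)$. By a diagonal argument, so is a cracktip. By (a), this contradicts the existence of a blow-down that is a line. So $s_n$ has a bounded subsequence, and $(u,K)$ is conical on some interval $(t,\infty)$. By Proposition \ref{prop_rigidity} it is a line or a hinge, and a line would disconnect the plane.
\end{proof}

For Theorem \ref{main3} we need one more lemma.

\begin{lemma}\label{lem_zero}
Let $(u,K)$ be a global minimizer such that $K$ has a single unbounded component $\Gamma$ and $K\setminus\Gamma$ is bounded. If every blow-down is a line or a triple junction, then $e(u)=0$.
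\end{lemma}

\begin{proof}
We may assume that $0\in\Gamma$ and $K\setminus\Gamma\Subset B_{R_0}$. The stress is orthogonal to $e(v)$ for every compactly supported $v\in H^1(\R^2\setminus\Gamma)$, and $\Gamma$ is connected. Hence $\sigma=\Co\nabla^2\phi$ in $\R^2$ for some $\phi\in H^2_{0,\Gamma}$. This is the construction of \cite[Proposition 4.3]{BCL} and \cite[Section 2.2]{LLN}, which uses only this orthogonality. Off $K$, the function $\phi$ is biharmonic.

Let $\zeta$ be a cut-off equal to $1$ on $B_{R_0}$, and $\eta$ a cut-off equal to $1$ on the support of $\zeta$. By \ref{P2}, $\eta u$ is an admissible variation, so $\int e(\eta u):\sigma=0$. Since $(1-\zeta)\phi\in H^2_{0,K}$, we also have $\int e(\eta u):\Co\nabla^2((1-\zeta)\phi)=0$. Subtracting gives $\int e(u):\Co\nabla^2(\zeta\phi)=0$. Taking for $\zeta$ the fourth power of a standard cut-off, we obtain, for $R>R_0$,
\begin{equation}\label{eq_cacc}
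\mathcal E(R):=\int_{B_R}|\nabla^2\phi|^2\le C\int_{B_{2R}}\left(\frac{|\nabla\phi|^2}{R^2}+\frac{\phi^2}{R^4}\right).
\end{equation}

Suppose that $\mathcal E\not\equiv0$. Since $\mathcal E(R)\le CR$, we can choose $R_n$ maximizing $R^{-1-p/2}\mathcal E(R)$ on $[n,\infty)$. The functions $\phi_n=\phi(R_n\cdot)/(R_n\mathcal E(R_n)^{1/2})$ satisfy
$$\int_{B_1}|\nabla^2\phi_n|^2=1,\qquad\int_{B_s}|\nabla^2\phi_n|^2\le s^{1+p/2}\quad\text{for }s\ge1.$$
By \ref{P5} they are bounded in $H^2_\loc$. Along a subsequence, $\phi_n\rightharpoonup\phi_\infty$, and $K/R_n$ converges to a line or a triple junction $K_\infty$. The limit $\phi_\infty$ is biharmonic off $K_\infty$. It belongs to $H^2_{0,K_\infty}$, because the connected sets $\Gamma/R_n$ converge to $K_\infty$ (see \cite[Section 6]{BCL}).

We apply \ref{P5} in balls of radius $s\to\infty$, centered at the vertex of $K_\infty$, or at $0$ for a line. The energy of $\phi_\infty$ on any fixed ball is $O(s^{-p/2})$, so $\phi_\infty=0$. By Rellich's theorem $\phi_n\to0$ in $H^1(B_2)$, which contradicts \eqref{eq_cacc}.
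\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Each unbounded component has length at least $R-O(1)$ in $B_R$, so there are finitely many by \ref{P1}. There is at least one, since otherwise the crack of a blow-down would be $\{0\}$, which is not admissible.

The unbounded components have locally finite length, so they are arcwise connected. By \ref{P4}, any point $z$ of such a component is joined in $K$ to a fixed ball by an arc of length at most $C(1+|z|)$. Hence the crack of every blow-down is connected. By \ref{P4} again, every blow-down is a line, a triple junction or a cracktip. The convergence of lengths in \ref{P1} then shows that there are at most three unbounded components.

If some blow-down is a cracktip, then $(u,K)$ is a cracktip by Theorem \ref{main2}(a). We assume from now on that none is. If there is one unbounded component, Lemma \ref{lem_zero} and \ref{P4} show that $(u,K)$ is a line or a triple junction. This proves (a).

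Suppose that there are at least two unbounded components, and that the blow-down along some $R_n\to\infty$ is a line, say $\R$. We claim that $K$ does not separate the points $\pm iR_n/2$ for large $n$. If it did, a single component of $K$ would separate them, by the Phragm\'en--Brouwer property of the plane \cite{Ne}. By flatness, this component would have length at least $(2-o(1))R_n$ in $B_{R_n}$. Another unbounded component would add $(1-o(1))R_n$. This contradicts $\Ha(K\cap B_{R_n})\le(2+o(1))R_n$.

By \ref{P2}, any given point of $\R^2\setminus K$ is joined off $K$ to one of the points $\pm iR_n/2$ when $n$ is large. Thus $\R^2\setminus K$ is connected, and $(u,K)$ is a hinge by Theorem \ref{main2}(b). This proves (b).
\end{proof}

\end{document}
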